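\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{theoremin}{Theorem}
\newtheorem{corollaryin}{Corollary}
\newtheorem{remarkin}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Extending the Ricci flow under a one-sided bound\\ on the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We estimate the curvature of a Ricci flow in terms of the negative part of its Ricci tensor. This gives a one-sided version of the curvature ratio estimate of Chen and Wang~\cite{CW}. It also settles, in all dimensions, the extension problem for flows whose Ricci curvature and volume are bounded below.

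Every Ricci flow $\{(X^m,g(t)),\,t\in I\}$ in this paper is connected and complete, with curvature bounded on compact subintervals of $I$. We write $d_t$ and $B_t(x,r)$ for the distance and the balls of $g(t)$, and put
\[
 P(t)=\sup_X|Ric|_{g(t)},\qquad Q(t)=\sup_X|Rm|_{g(t)},\qquad
 P_-(t)=\inf\{k\ge0:\ Ric_{g(t)}\ge -k\,g(t)\}.
\]
The main estimate of~\cite{CW} states that $Q(T)<2^{1+\epsilon^{-1}\int_0^TP\,dt}$ with $\epsilon=\epsilon(m)$, provided $Q(0)=1$ and $Q\le2$ on $[-\frac18,0]$. The shrinking sphere shows that $\int P_-\,dt$ alone cannot control $Q$. We prove that loss of volume is the only obstruction. Call a flow \emph{$(\kappa,r_0)$-thick} if
\[
 \Vol_{g(t)}B_t(x,r)\ge\kappa r^m\qquad\text{for all }x\in X,\ t\in I,\ 0<r\le r_0 .
\]

\begin{theoremin}[One-sided curvature ratio estimate]\label{thm:ratio}
For all $\kappa,T,\Lambda>0$ there is a constant $C=C(m,\kappa,T,\Lambda)$ such that the following holds. If $\{(X^m,g(t)),\,0\le t\le T\}$ is a $(\kappa,1)$-thick Ricci flow with
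\[
 Q(0)\le1,\qquad \int_0^TP_-(t)\,dt\le\Lambda,
\]
then $Q(t)\le C$ for all $t\in[0,T]$.
\end{theoremin}

The main step is the following estimate. Unlike the Ricci curvature estimate in~\cite{CW}, it assumes no bound on $|Rm|$.

\begin{theoremin}[Ricci curvature estimate]\label{thm:ricci}
For all $\kappa>0$ and $D\ge2$ there is a constant $A=A(m,\kappa,D)$ such that the following holds. Let $\{(X^m,g(t)),\,-A^2\le t\le0\}$ be a $(\kappa,A)$-thick Ricci flow, let $x_0\in X$, and assume that
\[
 \theta:=\max\{R(x_0,0),0\}+\int_{-A^2}^0P_-(t)\,dt\le A^{-1}.
\]
Then
\[
 \int_{-D}^{-1}\ \sup_{B_{-1}(x_0,D)}|Ric|_{g(t)}\,dt\le A\,\theta .
\]
\end{theoremin}

Here are the applications to singularities.

\begin{theoremin}[Singular time gap]\label{thm:gap}
There is a constant $\epsilon_0=\epsilon_0(m,\kappa)>0$ such that the following holds. Let $\{(X^m,g(t)),\,0\le t<T<\infty\}$ be a Ricci flow that is $(\kappa,r_0)$-thick for some $r_0>0$, and assume that $Q$ is unbounded. Then
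\[
 \limsup_{t\to T}\int_{2t-T}^{t}P_-(s)\,ds\ge\epsilon_0 .
\]
In particular, $\int_0^TP_-\,dt=\infty$ and $\displaystyle\limsup_{t\to T}\,(T-t)P_-(t)\ge\epsilon_0/\log2$.
\end{theoremin}

\begin{corollaryin}[Ricci curvature and volume bounded below]\label{cor:CY}
Let $\{(X^m,g(t)),\,0\le t<T<\infty\}$ be a Ricci flow on a closed manifold with $Ric\ge-\Lambda g$ for some constant $\Lambda$. Then either $\Vol_{g(t)}(X)\to0$ as $t\to T$, or the flow extends smoothly past $T$.
\end{corollaryin}

\begin{remarkin}
Two-sided conditions on $Ric$ that guarantee extension were found in \cite{Se,W2,CW,He,KMW}. On a closed manifold, $\int_0^TP\,dt<\infty$ makes the metrics uniformly equivalent, so the flow is thick. The extension criterion given by~\cite{CW} is therefore a special case of Theorem~\ref{thm:gap}.

Under a lower Ricci bound, Wang~\cite{W1} proved extension when $R\in L^{(m+2)/2}(X\times[0,T))$. Corollary~\ref{cor:CY} was proved for K\"ahler metrics by Z.~Zhang~\cite{Zh}, and for $m=3$ by Chen and Yuan~\cite{CY}, who asked whether it holds in general. The closest earlier work is Hallgren's~\cite{Ha}. He showed that the tangent flows of a counterexample are Ricci-flat cones, and that a simply connected four-dimensional counterexample converges to an orbifold. We exclude these singularities.
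\end{remarkin}

\begin{remarkin}
Neither hypothesis of Theorem~\ref{thm:ratio} can be dropped. We have already mentioned the sphere. The asymptotically conical shrinker of~\cite{FIK} generates a thick flow on which $(T-t)P_-(t)$ is constant. So the rate in Theorem~\ref{thm:gap} is optimal, and $L^1$ cannot be replaced by $L^p$ with $p<1$ in Theorem~\ref{thm:ratio}. For comparison, according to the recent preprints~\cite{O1,O2}, bounded scalar curvature implies extension for $m=4$ but not in high dimensions.

Our constant $C$ comes from a compactness argument. We do not obtain an explicit dependence on $\Lambda$ like the one in~\cite{CW}.
\end{remarkin}

The mechanism is linear. Near a Ricci-flat singular space, a suitable multiple of $Ric$ converges to a \emph{nonnegative} solution of the Lichnerowicz heat equation that satisfies the Bianchi identity. We show that such a tensor is bounded near the singular set.

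Section 2 prepares the limit spaces, using Bamler's theory. Section 3 treats the linear problem. Theorem~\ref{thm:ricci} is proved in Section 4, and the remaining results in Section 5.

\section{Heat kernel estimates and static limits}

Unless stated otherwise, $C$ and $c$ are positive constants depending on $m$ and $\kappa$. Let $\square=\partial_t-\Delta$, let $K(x,t;y,s)$ be its heat kernel, and let $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dv_{g(s)}$. The \emph{curvature radius} $\rho(x,t)$ is the supremum of all $r$ with $|Rm|_{g(t)}\le r^{-2}$ on $B_t(x,r)$. It is $1$-Lipschitz in $x$, and we put $\bar\rho=\min\{\rho,1\}$. For $s\le t$, the flow equation and the maximum principle give
\begin{equation}\label{eq:elem}
 d_t\le e^{\int_s^tP_-}d_s,\qquad R(\cdot,t)\ge-mP_-(s),\qquad |Ric|\le R+2mP_- .
\end{equation}

We use the following known facts. Bamler's results extend from closed manifolds to our class of flows by \cite[Appendix A]{Ba4}. In (F3)--(F6) the flow is $(\kappa,r)$-thick and defined on $[t-2r^2,t]$, and $s=t-r^2$.

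\begin{itemize}
\item[(F1)] \cite[Lemma 2.7, Proposition 3.12]{Ba1} The heat equation does not increase Lipschitz constants. For every $(x,t)$ and $s<t$ there is a point $z$, called a \emph{center} of $(x,t)$ at time $s$, with $\int d_s(z,\cdot)^2\,d\nu_{x,t;s}\le c_m^2(t-s)$. Here $c_m^2=(m-1)\pi^2/2+4$.
\item[(F2)] \cite[Theorem 4.1]{Ba1} Let $\Phi$ be the distribution function of the centered Gaussian of variance $2$. If $E$ and its complement have positive measure, then $x\mapsto\Phi^{-1}(\nu_{x,t;s}(E))$ is $(t-s)^{-1/2}$-Lipschitz for $g(t)$.
\item[(F3)] \cite[Theorems 7.2, 8.1]{Ba1} The pointed Nash entropy satisfies $\mathcal N_{x,t}(r^2)\ge-C$. At times in $[s,t]$, balls of radius $Dr$ have volume at most $C(D)r^m$. If $z$ is a center of $(x,t)$ at time $s$, then
\[
 K(x,t;y,s)\le Cr^{-m}\exp\big(-d_s(z,y)^2/9r^2\big).
\]
\item[(F4)] \cite[Corollary 9.5]{Pe} For every path $\gamma:[0,r^2]\to X$ from $x$ to $y$,
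\[
 K(x,t;y,s)\ge(4\pi r^2)^{-\frac m2}\exp\Big(-\frac1{2r}\int_0^{r^2}\sqrt\tau\,\big(R+|\dot\gamma|^2\big)_{g(t-\tau)}\,d\tau\Big).
\]
\item[(F5)] \cite[\S10]{Pe}, \cite{Lu}, \cite[Theorem 2.47]{Ba3} If $\rho(x,t)\ge r$, then $|Rm|\le(cr)^{-2}$ on $B_t(x,cr)$ at all times of the flow in $[t-c^2r^2,t+c^2r^2]$.
\item[(F6)] \cite[Theorem 2.28]{Ba3} Let $0<p<4$ and $E_{t'}=\{y:\int d_{t'}(y,\cdot)\,d\nu_{x,t;t'}<r\}$. Then
\[
 \int_s^t\int_{E_{t'}}\rho^{-p}\,dv\,dt'\le C_p\,r^{m+2-p}.
\]
(The domain lies in Bamler's neighborhood $P^*(x,t;r)$, and $\rho$ is at least his $r_{Rm}$.)
\item[(F7)] \cite[Theorem 10.1]{Pe} There are dimensional constants $\delta_m,c>0$ such that the following holds. If $R(\cdot,t)\ge-r^{-2}$ and $g(t)$ is $(1+\delta_m)$-equivalent to the Euclidean metric in a chart on $B_t(x,r)$, then $\rho(x,t+c^2r^2)\ge cr/2$, provided the flow exists at that time.
\end{itemize}

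We record two consequences. Let $s<s'\le t$, let $z_s,z_{s'}$ be centers of $(x,t)$ at these times (with $z_t=x$), and let $w$ be a center of $(y,s')$ at time $s$. By (F1),
\begin{equation}\label{eq:centers}
 d_s(w,z_s)\le d_{s'}(y,z_{s'})+3c_m\sqrt{t-s}.
\end{equation}
Next, comparing (F3) with (F4) for a constant path gives
\begin{equation}\label{eq:worldline}
 \int_s^t\max\{R(x,t'),0\}\,dt'\le1\quad\Longrightarrow\quad d_s(x,z_s)\le C\sqrt{t-s}.
\end{equation}
Without an upper bound on $R$, we can still locate the center in the later metric. The proof is Davies' weighted energy argument.

\begin{lemma}\label{lem:center}
In the situation of \textup{(F3)}, if $\int_s^tP_-\le1$, then $d_t(x,z)\le Cr$.
\end{lemma}

\begin{proof}
Let $r=1$, so that $R\ge-m/2$ on $[s,t]$. Let $w$ solve $\square w=0$, with $w(\cdot,s)$ the characteristic function of $B_s(z,2c_m)$. Then $w(x,t)\ge\frac34$, and (F2) gives $w(\cdot,t)\ge\frac12$ on $B_t(x,c)$.

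By \eqref{eq:elem}, the function $\phi=\min\{e^{-1}d_t(z,\cdot),N\}$ is $1$-Lipschitz at all times in $[s,t]$. Hence
\[
 \frac{d}{dt'}\int w^2e^{2\phi}\,dv\le\int\big(-2|\nabla w|^2+4w|\nabla w|-Rw^2\big)e^{2\phi}\,dv\le C\int w^2e^{2\phi}\,dv .
\]
At time $s$ the integral is at most $C$, by (F3). At time $t$ it is at least $c\,e^{2\phi(x)}$, by thickness. Now let $N\to\infty$.
\end{proof}

A sequence of pointed flows $\{(X_i^m,g_i(t),x_i),\,-A_i^2\le t\le0\}$ is called \emph{almost static} if $A_i\to\infty$, the $i$-th flow is $(\kappa,A_i)$-thick, and
\[
 \max\{R(x_i,0),0\}+\int_{-A_i^2}^0P_-\,dt\to0 .
\]

\begin{proposition}\label{prop:static}
After passing to a subsequence, an almost static sequence has a limit of the following kind. There are a pointed complete length space $(Z,d,o)$, an open dense subset $\cR$ with a Ricci-flat metric $g_Z$ whose length metric is $d$, and embeddings $\psi_i$ into $X_i$ of the members of an exhaustion of $\cR$. They satisfy:
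\begin{itemize}
\item[(a)] On compact subsets of $\cR\times(-\infty,0)$, $\psi_i^*g_i(t)\to g_Z$ smoothly, and $K_i(x_i,0;\psi_i(\cdot),\cdot)$ converges smoothly to a positive function with integral $1$ at each time.
\item[(b)] For each $D$, the following hold uniformly for $s,t\in[-D,-1/D]$. The slices $(X_i,g_i(t),x_i)$ converge to $(Z,o)$ in the pointed Gromov--Hausdorff sense, compatibly with $\psi_i$. We have $|d_s-d_t|\to0$ on $B_t(x_i,D)$. The centers of $(x_i,0)$ at time $t$ stay at bounded $d_t$-distance from $x_i$.
\item[(c)] If $y_i\to y\in Z$ and $t_i\to t<0$, then $\rho(y_i,t_i)\to\rho(y)$. Here $\rho(y)$ is the supremum of all $r\ge0$ such that $B(y,r)\subset\cR$ and $|Rm|\le r^{-2}$ on this ball.
\item[(d)] For $z\in Z$, $r>0$, $0<\sigma<1$ and $0<p<4$,
\[
 \kappa r^m\le\Vol B(z,r)\le Cr^m,\qquad \Vol\big(\{\rho<\sigma r\}\cap B(z,r)\big)\le C_p\,\sigma^pr^m .
\]
\end{itemize}
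\end{proposition}

\begin{proof}
By \eqref{eq:elem}, $R\ge-o(1)$ on $[1-A_i^2,0]$. Since
\[
 \frac d{dt}\int R\,d\nu_{x_i,0;t}=2\int|Ric|^2\,d\nu_{x_i,0;t},
\]
both $\int R\,d\nu_{x_i,0;t}$ and $\iint|Ric|^2\,d\nu_{x_i,0;t}\,dt$ tend to zero there. The entropy is bounded by (F3). These are the hypotheses of Bamler's theorem on static limits; see \cite[Theorems 2.4, 2.5, 2.16]{Ba3} and \cite[Theorem 9.21]{Ba2}.

That theorem provides $Z$, $\cR$ and maps $\psi_i$ satisfying (a). The maps preserve $\partial_t$ asymptotically, so we may take them independent of $t$. The theorem also gives two more facts:
\begin{itemize}
\item[(i)] For almost every $t<0$, $d_t(\psi_ip,\psi_iq)\to d(p,q)$ for all $p,q\in\cR$.
\item[(ii)] A point lies in $\cR$ if it is a limit of points whose two-sided parabolic neighborhoods of a fixed size have uniformly bounded curvature.
\end{itemize}

\emph{Convergence of the slices.} Let $t_i\to t<0$. By (a), $\limsup d_{t_i}(\psi_ip,\psi_iq)\le d(p,q)$. The opposite inequality follows from (i) at a later time and \eqref{eq:elem}.

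Fix $q\in\cR$, points $y_i\in B_{t_i}(\psi_iq,D)$ and a small $\sigma>0$, and put $s=t-\sigma^2$. Given $\delta>0$, choose a compact $\Omega\subset\cR$ such that $E_i=X_i\setminus\psi_i(\Omega)$ satisfies
\[
 \int\nu_{y,t_i;s}(E_i)\,d\nu_{x_i,0;t_i}(y)=\nu_{x_i,0;s}(E_i)\le\delta
\]
for large $i$. By (a), the $\nu_{x_i,0;t_i}$-measure of $B_{t_i}(\psi_iq,1)$ is bounded below. So (F2) gives $\nu_{y_i,t_i;s}(E_i)<\frac12$ if $\delta$ is small. Thus $\psi_i(\Omega)$ comes within $d_s$-distance $C\sigma$ of a center of $(y_i,t_i)$. Lemma~\ref{lem:center} and \eqref{eq:elem} give
\begin{equation}\label{eq:dense}
 d_{t_i}(y_i,\psi_i(\Omega))\le C\sigma .
\end{equation}
This proves Gromov--Hausdorff convergence with base points $\psi_iq$.

\emph{Comparison of two times.} Let $s<t<0$. A point close to $\psi_i(\Omega)$ at time $s$ stays close to it, by \eqref{eq:elem}. Hence $|d_s-d_t|\to0$ on $B_s(\psi_iq,D+2)$. The connected set $B_t(\psi_iq,D)$ then misses $\partial B_s(\psi_iq,D+1)$, so it lies in $B_s(\psi_iq,D+1)$.

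\emph{The base point.} By (a), the centers of $(x_i,0)$ stay at bounded distance from $\psi_iq$. By Lemma~\ref{lem:center}, $d_0(x_i,\psi_iq)$ is then bounded. For $p\in\cR$, (a) and (F5) show that $\int_{-1}^0|R|(\psi_ip,t)\,dt\to0$, locally uniformly in $p$. So \eqref{eq:centers} and \eqref{eq:worldline} give
\[
 d_{-1}(\psi_ip,\psi_iq)\le d_0(\psi_ip,\psi_iq)+C .
\]
Together with \eqref{eq:dense}, this shows that $d_0(\cdot,\psi_iq)\ge D-C$ on $\partial B_{-1}(\psi_iq,D)$ for large $i$. If $D$ is large, a minimizing $g_i(0)$-geodesic from $\psi_iq$ to $x_i$ cannot meet this sphere. Therefore $d_{-1}(x_i,\psi_iq)$ is bounded, which completes (b).

In (c), $\liminf\rho(y_i,t_i)\ge\rho(y)$ follows from (a) and (b). The opposite inequality follows from (F5) and (ii).

For (d), we may rescale so that $r=1$. Take $q\in\cR\cap B(z,1)$ and apply (F6) at the point $(\psi_iq,-1)$, at a large fixed scale. Using \eqref{eq:worldline}, we find $t_i\in[-2,-1]$ with $P_-(t_i)\to0$ and $\int_{B_{t_i}(\psi_iq,3)}\rho^{-p}\,dv\le C_p$. Now use (c) and the volume convergence theorem~\cite{CC}.
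\end{proof}

Let $\cZ$ be the class of all these limit spaces, for fixed $m$ and $\kappa$. It is invariant under scaling. By a diagonal argument, any sequence of pointed spaces in $\cZ$ subconverges to a space in $\cZ$. The functions $\rho$ converge as well, so the convergence is smooth on the regular part of the limit. Each $Z\in\cZ$ is a noncollapsed limit of manifolds with $Ric\ge-o(1)$. Its tangent cones are therefore metric cones~\cite{CC}, and they lie in $\cZ$.

The geometry of $\cR$ is bounded at the scale $\rho$. So there are smooth functions $0\le\eta_\sigma\le1$, equal to $0$ on $\{\rho\le\sigma\}$ and to $1$ on $\{\rho\ge2\sigma\}$, with
\[
 |\nabla\eta_\sigma|^2+|\Delta\eta_\sigma|\le C\sigma^{-2}.
\]
By (d), $\nabla\eta_\sigma$ and $\Delta\eta_\sigma$ tend to zero in $L^1$ on bounded sets as $\sigma\to0$.

\section{Linear estimates}

Let $Z\in\cZ$. Integrals and infima over subsets of $Z$ are taken over their regular parts. A \emph{nonnegative solution} is a smooth family of symmetric $2$-tensors $h(t)\ge0$ on $\cR$, with trace $H$, such that
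\begin{equation}\label{eq:lich}
 \partial_th_{ij}=\Delta h_{ij}+2R_{ikjl}h_{kl},\qquad \dvg h=\tfrac12\,dH,
\end{equation}
and, for $s<t$ and $p\in\cR$,
\begin{equation}\label{eq:harnack}
 H(p,t)\ge\int\big(4\pi(t-s)\big)^{-\frac m2}e^{-\frac{d(p,\cdot)^2}{4(t-s)}}\,H(\cdot,s)\,dv .
\end{equation}
Note that $|h|\le H$ and $\partial_tH=\Delta H$.

These solutions have a compactness property. Suppose that $(Z_j,z_j)\to(Z,z)$, that the time intervals of $h_j$ exhaust $(-\infty,1]$, and that $\inf_{B(z_j,1)}H_j(\cdot,1)\le1$. Then \eqref{eq:harnack} gives local $L^1$ bounds. By parabolic regularity and Fatou's lemma, a subsequence converges smoothly on $\cR\times(-\infty,1)$ to a nonnegative solution.

\begin{lemma}\label{lem:linearize}
In Proposition~\ref{prop:static}, suppose that $0<\theta_i\to0$, $R(x_i,0)\le\theta_i$ and $\int P_-\,dt=o(\theta_i)$. Then a subsequence of $h_i=\theta_i^{-1}\psi_i^*Ric_{g_i}$ converges smoothly on $\cR\times(-\infty,0)$ to a nonnegative solution.
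\end{lemma}

\begin{proof}
By \eqref{eq:elem}, there are $a_i=o(\theta_i)$ such that $w_i=\theta_i^{-1}(R+a_i)\ge0$ on $[1-A_i^2,0]$. Since $\square w_i\ge0$,
\begin{equation}\label{eq:super}
 w_i(x,t)\ge\int w_i\,d\nu_{x,t;s}.
\end{equation}
Take $(x,t)=(x_i,0)$. By Proposition~\ref{prop:static}(a), $w_i$ is bounded in $L^1_{loc}(\cR\times(-\infty,0))$. By \eqref{eq:elem}, so is $h_i$.

The evolution equation of $Ric$ is a linear parabolic system for $h_i$, and its coefficients converge smoothly to those of \eqref{eq:lich}. Hence a subsequence converges smoothly. The limit satisfies the Bianchi identity, and it is nonnegative because $\int P_-\,dt=o(\theta_i)$. Finally, \eqref{eq:harnack} follows from \eqref{eq:super} and (F4), applied to almost minimizing paths in $\cR$ parametrized proportionally to $\sqrt\tau$.
\end{proof}

The purpose of this section is the following removable singularity result.

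\begin{proposition}\label{prop:bounded}
A nonnegative solution defined on an open time interval $I$ is bounded on $(B\cap\cR)\times J$, for every ball $B\subset Z$ and every compact $J\subset I$.
\end{proposition}

If $m\le3$, Proposition~\ref{prop:static}(d) forces $\cR=Z$ and there is nothing to prove. So let $m\ge4$. We begin with time-independent solutions. The first half of the next proof is modeled on the monotonicity formula for stationary varifolds, with $h-\frac12Hg$ as the stress tensor.

\begin{lemma}\label{lem:stationary}
If $h$ is a time-independent nonnegative solution and $z\in Z$, then
\[
 \liminf_{r\to0}\ r^2\inf_{B(z,r)}H=0 .
\]
\end{lemma}

\begin{proof}
Suppose not, and put $E(r)=r^2\inf_{B(z,r)}H$. Choose $r_j\le1/j$ with $E(r_j)\le2\inf_{(0,1/j]}E$. Dilate $Z$ by $1/r_j$, normalize $h$ so that $\inf_{B(z,1)}H=1$, and pass to a limit. We may thus assume that $Z$ is a metric cone with vertex $z$, and that
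\begin{equation}\label{eq:lower}
 H\ge\tfrac12\ell^{-2}\quad\text{on }B(z,1),\qquad\text{where }\ell=d(z,\cdot).
\end{equation}
In particular $z\notin\cR$. The field $V=\ell\nabla\ell$ is smooth on $\cR$, with $\nabla V=\mathrm{id}$ and $Rm(\cdot,\cdot)V=0$. By \eqref{eq:harnack}, $H$ is integrable on bounded sets.

\begin{claim}\label{cl:finite}
$\displaystyle\int_{B(z,1/2)}\ell^{-m}\,h(V,V)\,dv<\infty$.
\end{claim}

Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[\frac34,\infty)$. For $L>0$ put $\Psi=L(1-e^{-H/L})\le\min\{H,L\}$. Since $H$ is harmonic,
\[
 -\Delta\Psi=L^{-1}e^{-H/L}|\nabla H|^2 .
\]
Multiply by $\zeta(\ell/2)\eta_\sigma$, move the Laplacian onto this factor, and let $\sigma\to0$. The terms with derivatives of $\eta_\sigma$ disappear because $\Psi\le L$. Since $\Psi\le H$, we obtain
\begin{equation}\label{eq:energy}
 \int_{B(z,1)\cap\{H\le2L\}}|\nabla H|^2\,dv\le CL\int_{B(z,2)}H\,dv .
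\end{equation}

For $a>0$ let $\phi(\ell)=(\ell^2+a^2)^{(2-m)/2}\zeta(\ell)$. The tensor $S=h-\frac12Hg_Z$ is divergence free, and $|S|\le CH$. Test it against the field $\eta_\sigma\,\zeta(H/2L)\,\phi V$.

On the support of this field $|S|\le CL$, so the term with $\nabla\eta_\sigma$ tends to zero as $\sigma\to0$. By \eqref{eq:energy}, the term with $\nabla H$ is at most a constant, independent of $L$, times
\[
 \int_{B(z,1)\cap\{L\le H\le2L\}}|\nabla H|\,dv\le C'\Big(L\,\Vol\big(B(z,1)\cap\{H\ge L\}\big)\Big)^{1/2}.
\]
Here $C'$ depends on $h$. The right side tends to zero as $L\to\infty$, because $H$ is integrable. Hence $\int\langle S,\nabla(\phi V)\rangle\,dv=0$, that is,
\[
 \int\ell\phi'\,h(\nabla\ell,\nabla\ell)\,dv=\frac12\int\big((m-2)\phi+\ell\phi'\big)H\,dv .
\]
We have
\[
 (m-2)\phi+\ell\phi'=(m-2)a^2(\ell^2+a^2)^{-m/2}\zeta+\ell(\ell^2+a^2)^{(2-m)/2}\zeta'\ge-C .
\]
Since $\phi'\le0$ and $h\ge0$, it follows that
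\[
 (m-2)\int_{B(z,1/2)}(\ell^2+a^2)^{-m/2}\,h(V,V)\,dv\le C\int_{B(z,1)}H\,dv .
\]
Letting $a\to0$ proves Claim~\ref{cl:finite}.

\medskip
We now use the tensor equation. By \eqref{eq:lich} and $Rm(\cdot,\cdot)V=0$, we have $(\Delta h)(V,V)=0$. Therefore
\[
 \Delta\big(h(V,V)\big)=2V(H)+2H,\qquad \dvg\big(h(V,\cdot)\big)=\tfrac12V(H)+H,
\]
and so
\begin{equation}\label{eq:key}
 2H=4\dvg\big(h(V,\cdot)\big)-\Delta\big(h(V,V)\big).
\end{equation}

Let $r$ be small. By Proposition~\ref{prop:static}(d), there is a point $p$ with $r\le\ell(p)\le2r$ and $\rho(p)\ge2cr$, where $c\le\frac12$. Let $\xi$ be a standard cutoff function for $B(p,cr)$, and multiply \eqref{eq:key} by $\xi^2$. Since $h\ge0$, we have $|h(V,\nabla\xi)|^2\le h(V,V)\,H\,|\nabla\xi|^2$. Integration by parts gives
\[
 \int H\xi^2\,dv\le\int h(V,V)\big(16|\nabla\xi|^2+|\Delta\xi^2|\big)\,dv\le Cr^{-2}\int_{B(p,cr)}h(V,V)\,dv .
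\]
By \eqref{eq:lower}, the left side is at least $cr^{m-2}$. Thus
\[
 \int_{\{r/2\le\ell\le3r\}}\ell^{-m}\,h(V,V)\,dv\ge c
\]
for every small $r$. This contradicts Claim~\ref{cl:finite}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
After scaling and translating, it suffices to assume $[-3,3]\subset I$ and to bound $H$ on $B(z_0,\frac12)\times[-\frac14,\frac14]$. In this proof, constants may depend on $h$ and $z_0$.

We first average in time. For $|t|\le1$ let
\[
 \tilde h(t)=\int_{-1}^1(1-s^2)^{m+1}h(t+s)\,ds,\qquad \hat H=\int_{-2}^2H(\cdot,s)\,ds .
\]
Then $\tilde h$ is a nonnegative solution, whose trace we denote by $\tilde H$. By \eqref{eq:harnack}, $\hat H$ is integrable on bounded sets. For $r>0$ and $|s|\le1$ we have $(1-s^2)^m\le r^{-1}(1-s^2)^{m+1}+r^m$. Hence
\begin{equation}\label{eq:slow}
 |\partial_t\tilde h|\le Cr^{-1}\tilde H+Cr^m\hat H .
\end{equation}
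Put
\[
 E(z,r)=r+r^2\inf_{B(z,r)}\tilde H(\cdot,r^2).
\]

\begin{claim}\label{cl:decay}
There are $\lambda_0,r_0>0$ such that, for all $z\in B(z_0,3)$ and $r\le r_0$, some $\lambda\in[\lambda_0,\frac12]$ satisfies $E(z,\lambda r)\le\frac12E(z,r)$.
\end{claim}

Otherwise there are $z_j$ and $r_j\to0$ with $E(z_j,\lambda r_j)>\frac12E(z_j,r_j)$ for all $\lambda\in[\frac1j,\frac12]$. Dilate parabolically by $1/r_j$, and normalize $\tilde h$ so that its trace is $r_j^2\tilde H/E(z_j,r_j)$. A subsequence converges to a nonnegative solution $h'$ on a pointed space $(Z',z')$ in $\cZ$.

We have $E(z_j,r_j)\ge r_j$. So \eqref{eq:slow} with $r=r_j$ shows that the rescaled time derivatives are $O(r_j)$ in $L^1_{loc}$. Thus $h'$ is time-independent. It also satisfies
\[
 \lambda+\lambda^2\inf_{B(z',\lambda)}\tr h'\ge\tfrac12\qquad\text{for all }\lambda\le\tfrac12 .
\]
This contradicts Lemma~\ref{lem:stationary} and proves Claim~\ref{cl:decay}.

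\medskip
Iterating the claim and using \eqref{eq:harnack}, we find $\delta\in(0,1)$ such that
\[
 \int_{B(z,r)}\tilde H(\cdot,0)\,dv\le Cr^{m-2+2\delta}\qquad\text{for }z\in B(z_0,3),\ r\le r_0 .
\]
By Proposition~\ref{prop:static}(d), the set $\{\rho<r\}\cap B(z_0,2)$ is covered by $Cr^{4-\delta-m}$ balls of radius $r$. So the integral of $\tilde H(\cdot,0)$ over this set is at most $Cr^{2+\delta}$. Summing over dyadic $r$ gives
\begin{equation}\label{eq:hardy}
 \int_{-3/4}^{3/4}\int_{B(z_0,2)}H\,\bar\rho^{-2}\,dv\,ds<\infty .
\end{equation}

Fix $p\in\cR\cap B(z_0,\frac12)$ and $|t|\le\frac14$. Let $\Gamma(q,s)$ be the minimal heat kernel of $\cR$, evaluated at $(p,q,t-s)$. It satisfies
\[
 \Gamma\le C(t-s)^{-m/2}e^{-d(p,q)^2/C(t-s)} .
\]
Indeed, the Dirichlet kernels of compact subdomains are limits of Dirichlet kernels in manifolds with $Ric\ge-o(1)$, where the Li--Yau bound~\cite{LY} applies. By interior estimates, $\Gamma+\bar\rho|\nabla\Gamma|\le C(a)$ at parabolic distance at least $a$ from $(p,t)$.

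Choose a smooth cutoff $\phi$ that equals $1$ on $B(z_0,1)\times[-\frac12,1]$ and vanishes outside $B(z_0,2)\times(-\frac34,1]$, with $|\partial_s\phi|+|\nabla\phi|^2+|\Delta\phi|\le C\bar\rho^{-2}$. For small $\sigma$, Green's formula gives
\[
 H(p,t)=\int_{-3/4}^t\int H\Big(\Gamma\,(\partial_s+\Delta)(\phi\eta_\sigma)+2\langle\nabla\Gamma,\nabla(\phi\eta_\sigma)\rangle\Big)\,dv\,ds .
\]
By \eqref{eq:hardy}, the terms containing derivatives of $\eta_\sigma$ tend to zero with $\sigma$. The other terms are supported at a definite distance from $(p,t)$. They are therefore bounded by a fixed multiple of the integral in \eqref{eq:hardy}, independently of $(p,t)$.
\end{proof}

\section{Ricci curvature estimates}

Proposition~\ref{prop:bounded} lets us carry the smallness of $R$ from one scale to a smaller one without loss.

\begin{lemma}\label{lem:step}
For each $D\ge2$ there is $\epsilon=\epsilon(m,\kappa,D)\in(0,1)$ such that the following holds. Suppose that a flow on $[-\epsilon^{-2},0]$ is $(\kappa,\epsilon^{-1})$-thick, and that
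\[
 0<\theta\le\epsilon,\qquad R(x_0,0)\le\theta,\qquad \int_{-\epsilon^{-2}}^0P_-\,dt\le\epsilon\theta .
\]
Then for every $t\in[-D,-1/D]$ and $x\in B_t(x_0,D)$ there are $r\in[\epsilon,1/D]$ and $y\in B_t(x,r)$ with
\[
 r^2R(y,t+r^2)\le\theta .
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\epsilon_i\to0$, at points $(x_i',t_i)$. They form an almost static sequence. We may assume that $(x_i',t_i)\to(z,t)$, and that $\theta_i^{-1}Ric$ converges to a nonnegative solution $h$, by Lemma~\ref{lem:linearize}.

By Proposition~\ref{prop:bounded}, $H$ is bounded near $(z,t)$. So there are a small $r>0$ and $p\in\cR\cap B(z,r/2)$ with $r^2H(p,t+r^2)<1$. For large $i$, this $r$ and $y=\psi_i(p)$ satisfy the conclusion, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
We may assume $\theta>0$, since for $\theta=0$ the strong maximum principle gives $Ric=0$. Let $L=L(m,\kappa,D)$ be a large constant, to be fixed in \eqref{eq:nested}. In this proof $C$ may depend on $D$ and $L$, but not on $A$, which is chosen last. Put
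\[
 \cU=\{(x,t):\ -3L\le t\le-1,\ x\in B_t(x_0,10L)\}.
\]
Let $\epsilon=\epsilon(m,\kappa,10L)$ be given by Lemma~\ref{lem:step}, and let $\theta'=\theta/\epsilon$. Call a radius $r$ \emph{good} for $(x,t)$ if $r^2R(y,t+r^2)\le\theta'$ for some $y\in B_t(x,r)$.

When $A$ is large, Lemma~\ref{lem:step} applied with $\theta'$ gives a good radius for every point of $\cU$. Rescale by this radius and take $(y,t+r^2)$ as the new base point. The hypotheses of the lemma hold again, because $\int P_-\,dt$ is scale invariant. By induction,
\begin{equation}\label{eq:good}
 \text{for }(x,t)\in\cU\text{ and }0<r\le1,\text{ there is a good radius in }[\epsilon r,r].
\end{equation}
Moreover, any sequence of such rescalings with $A\to\infty$ is almost static.

\begin{claim}\label{cl:pointwise}
If $A$ is large, then $\bar\rho^{2}|Ric|+\bar\rho^{3}|\nabla R|\le C\theta$ on $\cU$.
\end{claim}

Otherwise take counterexamples $(x_i',t_i)$ with $A_i\to\infty$, at which the left side divided by $\theta_i$ tends to infinity. Rescale at a good radius in $[\epsilon\bar\rho,\bar\rho]$. Then $\rho(x_i',-1)\ge1$ and $(|Ric|+|\nabla R|)(x_i',-1)/\theta_i\to\infty$.

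Choose $\tilde\theta_i\to0$ with $\tilde\theta_i/\theta_i\to\infty$ so slowly that the last limit remains true for $\tilde\theta_i$. The points $x_i'$ subconverge to a point of $\cR$, by Proposition~\ref{prop:static}(c). Lemma~\ref{lem:linearize}, applied with $\tilde\theta_i$, now gives a contradiction. This proves Claim~\ref{cl:pointwise}.

\begin{claim}\label{cl:slice}
If $A$ is large, $-3L\le s\le-1$, $y\in B_s(x_0,8L)$ and $0<\sigma\le r\le1$, then
\begin{equation}\label{eq:slice}
 \Vol_{g(s)}\big(\{\rho(\cdot,s)<\sigma\}\cap B_s(y,r)\big)\le C\sigma^{7/2}r^{m-7/2}.
\end{equation}
Consequently, for $x\in X$, $s<t\le-1$ and $\sigma>0$,
\begin{equation}\label{eq:prob}
 \nu_{x,t;s}\big(\{\bar\rho(\cdot,s)<\sigma\}\cap B_s(x_0,8L)\big)\le C\Big(\frac{\sigma^2}{t-s}\Big)^{7/4}.
\end{equation}
\end{claim}

Apply Proposition~\ref{prop:static}(d) with $p=15/4$. In any space of $\cZ$, a $\lambda r/2$-separated subset of $\{\rho\le\lambda r\}\cap\overline{B(z,r)}$ has at most $C_0\lambda^{15/4-m}$ points, where $C_0=C_0(m,\kappa)$. Fix $\lambda<\frac12$ with $C_0\lambda^{1/4}\le1$.

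By \eqref{eq:good} and Proposition~\ref{prop:static}(b),(c), the following holds once $A$ is large. For $(y,s)\in\cU$ and $r\le1$, the set $\{\rho(\cdot,s)<\lambda r\}\cap B_s(y,r)$ is covered by at most $\lambda^{7/2-m}$ balls of radius $\lambda r$ centered in this set. After $j$ iterations, $\{\rho(\cdot,s)<\lambda^jr\}\cap B_s(y,r)$ is covered by at most $\lambda^{j(7/2-m)}$ balls of radius $\lambda^jr$. All centers remain in $B_s(y,2r)$. The volume bound in (F3) now gives \eqref{eq:slice}.

For \eqref{eq:prob}, put $r=\min\{1,\sqrt{t-s}\}$, which is comparable to $\sqrt{t-s}$. The case $\sigma\ge r$ is trivial. If $\sigma<r$, cover $B_s(x_0,8L)$ by $r$-balls whose centers are $r$-separated. For $N\ge1$, at most $CN^m$ of them lie within distance $Nr$ of a center of $(x,t)$. Apply \eqref{eq:slice} and the Gaussian bound of (F3) on each ball, and sum. This proves Claim~\ref{cl:slice}.

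\medskip
Next we localize. For $-3L<t\le-1$ define
\[
 w(x,t)=|t|+\int d_{-3L}(x_0,\cdot)\,d\nu_{x,t;-3L}.
\]
Then $w\ge|t|$, $|\nabla w|\le1$ and $\square w=-1$. Let $z$ be a center of $(x,t)$ at time $-3L$. By (F1) and Lemma~\ref{lem:center},
\[
 \big|w(x,t)-|t|-d_{-3L}(x_0,z)\big|+d_t(x,z)\le C(m,\kappa)\sqrt L .
\]
By Proposition~\ref{prop:static}(b), once $A$ is large we have $|d_s-d_t|\le1$ on $B_t(x_0,10L)$ for all $s,t\in[-3L,-1]$. Using also \eqref{eq:elem}, we can fix $L$ so that the sets $\Omega_a=\{w<a\}$ satisfy
\begin{equation}\label{eq:nested}
 B_{-1}(x_0,D)\times[-D,-1]\subset\Omega_L\subset\Omega_{L+1}\subset\{(x,t):\ t>-2L,\ x\in B_t(x_0,8L)\}.
\end{equation}
Let $P_a(t)$ be the supremum of $|Ric|$ over the time-$t$ slice of $\Omega_a$, with $P_a(t)=0$ if the slice is empty. Put $J(a)=\int P_a\,dt$, which is finite.

Fix $L\le a<b\le L+1$. Let $\phi$ be a cutoff function of $w$, equal to $1$ for $w\le\frac{a+b}2$ and to $0$ for $w\ge b$, with $|\nabla\phi|^2+|\square\phi|\le C(b-a)^{-2}$. For $(x,t)\in\Omega_a$, Duhamel's formula for $\phi R$ reads
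\begin{equation}\label{eq:duhamel}
 R(x,t)=\int_{-3L}^t\int\Big(2\phi|Ric|^2+R\,\square\phi-2\langle\nabla\phi,\nabla R\rangle\Big)\,d\nu_{x,t;s}\,ds .
\end{equation}

Suppose that $w(y,s)\ge\frac{a+b}2$, and let $z$ be a center of $(x,t)$ at time $s$. Since $w-|t|$ is a $1$-Lipschitz solution of the heat equation,
\[
 \tfrac12(b-a)\le d_s(z,y)+c_m\sqrt{t-s}+(t-s).
\]
So (F3) gives $K(x,t;y,s)\le C(b-a)^{-m}$ wherever the derivatives of $\phi$ are nonzero. By \eqref{eq:slice}, the integral of $\bar\rho^{-3}$ over $\Omega_{L+1}$ is at most $C$. By Claim~\ref{cl:pointwise}, the last two terms in \eqref{eq:duhamel} therefore contribute at most $C\theta(b-a)^{-m-2}$.

For the first term, Claim~\ref{cl:pointwise} shows that $|Ric|>\mu$ implies $\bar\rho^2<C\theta/\mu$. By \eqref{eq:prob},
\[
 \int\phi|Ric|^2\,d\nu_{x,t;s}\le W(s,t):=\int_0^{P_b(s)}2\mu\,\min\Big\{1,\ C\Big(\frac{\theta}{\mu(t-s)}\Big)^{7/4}\Big\}\,d\mu .
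\]
The function $W$ does not depend on $x$. Since $7/4>1$,
\[
 \int_s^\infty W(s,t)\,dt\le\int_0^{P_b(s)}2\mu\cdot\frac{C\theta}{\mu}\,d\mu\le C\theta\,P_b(s).
\]
Now use $|Ric|\le R+2mP_-$, take the supremum over $x$ in \eqref{eq:duhamel}, and integrate in $t$. We get
\[
 J(a)\le C\theta\,(b-a)^{-m-2}+C\theta\,J(b).
\]
For large $A$ we have $C\theta\le\frac12$. Iterate along $a_j=L+1-\beta^j$, $j\ge0$, where $\beta\in(0,1)$ satisfies $\beta^{-m-2}<2$. Since $J(L+1)<\infty$, this gives $J(L)\le C\theta$. In view of \eqref{eq:nested}, the theorem follows by taking $A\ge C$.
\end{proof}

\section{Riemannian curvature estimates}

To apply Theorem~\ref{thm:ricci}, we need points where $R$ is small. Fix a base point $(x_0,0)$, and let $z_t$ denote a center of it at time $t$. Write $K(x_0,0;\cdot,t)=(4\pi|t|)^{-m/2}e^{-f}$, and put
\[
 \mathcal E(\tau)=\int_{-2\tau}^{-\tau}\Big(P_-(t)+2|t|\int\Big|Ric+\nabla^2f-\frac{g}{2|t|}\Big|^2d\nu_{x_0,0;t}\Big)\,dt .
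\]
By Perelman's formula~\cite{Pe}, the second term contributes $\mathcal W(\tau)-\mathcal W(2\tau)$, where $\mathcal W$ is the pointed entropy. The function $\mathcal W$ is nonincreasing, and $2\mathcal N_{x_0,0}(2\tau)\le\mathcal W(\tau)\le0$.

The next lemma rests on the observation of Carrillo and Ni~\cite{CN} that a shrinker with $Ric\ge0$ and Euclidean volume growth has $R=0$. Singular versions appear in~\cite{Ha,DWZ}. We give a proof because our lower bound on $Ric$ is only integrable in time.

\begin{lemma}\label{lem:shrinker}
For each $\eta>0$ there is $\delta=\delta(m,\kappa,\eta)>0$ such that the following holds. If a flow on $[-\delta^{-2},0]$ is $(\kappa,\delta^{-1})$-thick and $\mathcal E(1)\le\delta$, then $R(y,t)\le\eta$ for some $t\in[-2,-1]$ and $y\in B_t(z_t,1)$.
\end{lemma}

\begin{proof}
Take counterexamples with $\delta_i\to0$. By (F6) and Chebyshev's inequality, we can choose $t_i\in[-2,-1]$ with two properties. The integrand of $\mathcal E(1)$ at $t_i$ tends to zero, and $\int_{B_{t_i}(z_{t_i},j)}\rho^{-3}\,dv$ stays bounded for each $j$.

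A subsequence of the slices $(X_i,g_i(t_i),z_{t_i})$ converges to a noncollapsed Ricci limit space $(Z,o)$, with $\kappa r^m\le\Vol B(o,r)\le Cr^m$. We may assume that the functions $\rho$ converge too. By (F5), the convergence is smooth on $\cR=\{\rho>0\}$, where $Ric\ge0$. On bounded sets, $\Vol\{\rho<\sigma\}=O(\sigma^3)$. In particular, $Z\setminus\cR$ is a closed set of codimension at least $3$. Hence $\cR$ is connected, and its length metric is the metric of $Z$ \cite[II, \S3]{CC}.

By (F3), the kernels $K_i(x_0,0;\cdot,t_i)$ subconverge smoothly on $\cR$ to a function $u\le Ce^{-d(o,\cdot)^2/C}$ with integral $1$. Rescale so that $t_i\to-1$. On a component of $\{u>0\}$, the function $F=-\log u+\mathrm{const}$ satisfies, for a suitable constant,
\[
 Ric+\nabla^2F=\tfrac12g,\qquad R+|\nabla F|^2=F,\qquad \nabla R=2Ric(\nabla F).
\]
Since $R\ge0$, the function $\sqrt F$ is $\frac12$-Lipschitz along paths. Therefore this component is all of $\cR$, and $F$ is comparable to $d(o,\cdot)^2$ at infinity.

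Let $\chi=\chi(R)\ge0$ be a bounded, nonincreasing Lipschitz function of $R$. Then $\langle\nabla\chi,\nabla F\rangle\le0$. For $0<\alpha\le1$, apply the divergence theorem to $\chi e^{-\alpha F}\nabla F$. The singular set contributes nothing, since it can be cut off by functions of $\rho$ whose gradients tend to zero in $L^1$ on bounded sets. We obtain
\[
 \int\chi\,e^{-\alpha F}\Big(\frac m2-R-\alpha(F-R)\Big)\,dv\ge0,
\]
which is equivalent to
\begin{equation}\label{eq:alpha}
 \frac d{d\alpha}\Big(\alpha^{\frac m2}\int\chi e^{-\alpha F}dv\Big)\ge(1-\alpha)\,\alpha^{\frac m2-1}\int\chi Re^{-\alpha F}dv .
\end{equation}

Taking $\chi=1$ and integrating over $(0,1)$ shows that
\[
 \liminf_{\alpha\to0}\ \alpha^{\frac m2}\int Re^{-\alpha F}dv=0 .
\]
Next take $\chi=\max\{1-R/\beta,0\}$ with $\beta>0$, so that $1\le\chi+R/\beta$. By the volume growth of $Z$ and \eqref{eq:alpha},
\[
 0<\liminf_{\alpha\to0}\ \alpha^{\frac m2}\int e^{-\alpha F}dv\le\int\chi e^{-F}dv .
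\]
Letting $\beta\to0$, we see that $R$ vanishes somewhere. Since $\Delta R-\langle\nabla F,\nabla R\rangle\le R$, the strong maximum principle gives $R\equiv0$ on $\cR$. Any point of $\cR\cap B(o,\frac12)$ now yields a contradiction.
\end{proof}

Theorems~\ref{thm:ratio} and~\ref{thm:gap} are both consequences of the next proposition. Its proof uses the principle of~\cite{CW}, see also~\cite{He}, that a small bi-Lipschitz change cannot create much curvature.

\begin{proposition}\label{prop:sequence}
There is $\epsilon_0=\epsilon_0(m,\kappa)>0$ such that the following holds. Let $g_i$ be $(\kappa,r_0)$-thick flows on a fixed interval $[-T,0]$. Suppose that, for every sufficiently small $\tau>0$,
\[
 \limsup_{i\to\infty}Q_i(-\tau)<\infty,\qquad \limsup_{i\to\infty}\int_{-2\tau}^{-\tau}P_{-,i}\,dt\le\epsilon_0 .
\]
Then $Q_i(0)$ is bounded.
\end{proposition}

\begin{proof}
Suppose that $|Rm|(x_i,0)\to\infty$ along a subsequence, and use $(x_i,0)$ as base points. The entropies $\mathcal W_i$ are monotone, and they are uniformly bounded for small $\tau$ by (F3). So a subsequence converges pointwise to a bounded monotone function, which has a limit as $\tau\to0$. Hence, for every sufficiently small $\tau$,
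\begin{equation}\label{eq:pinched}
 \mathcal E_i(\tau)\le2\epsilon_0\qquad\text{for large }i .
\end{equation}

\begin{claim}\label{cl:smallric}
Let $N\ge4$ and $\eta>0$. If $\epsilon_0=\epsilon_0(m,\kappa,N,\eta)$ is small, then for every sufficiently small $\tau$ and all large $i$,
\[
 \int_{-N\tau}^{-\tau}\ \sup_{B_{-\tau}(z_{-\tau},N\sqrt\tau)}|Ric|_{g_i(t)}\,dt\le\eta .
\]
\end{claim}

Rescale so that $\tau=1$. For any fixed $A\ge2$, \eqref{eq:pinched} gives $\int_{-2A^2}^{-1/4}P_-\,dt\le C\epsilon_0\log A$. Apply Lemma~\ref{lem:shrinker} on $[-\frac12,-\frac14]$. It gives a time $t'$ in this interval and a point $y\in B_{t'}(z_{t'},1)$ at which $R(y,t')$ is as small as we wish, provided $\epsilon_0$ is small.

By Proposition~\ref{prop:static}(b) and a contradiction argument, $y$ then lies within $d_{-1}$-distance $C$ of a center of $(y,t')$ at time $-1$. By \eqref{eq:centers}, $d_{-1}(y,z_{-1})\le C$. Now apply Theorem~\ref{thm:ricci} with base point $(y,t')$, time unit $1+t'$, and $D=2(N+C)$. This proves Claim~\ref{cl:smallric}.

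\medskip
We will choose a small $\eta=\eta(m)$ and large constants $\Lambda$ and $N$ depending on $m$ and $\kappa$. These determine $\epsilon_0$. Fix a small $\tau_0$, and put $\tau_j=N^{-j}\tau_0$ and $z_j=z_{-\tau_j}$. Let $J$ be an integer independent of $i$, to be chosen below. Take $i$ so large that Claim~\ref{cl:smallric} holds at $\tau_1,\dots,\tau_J$, and put $y=z_J$.

We first show that, for some $D_0=D_0(m,\kappa)$ independent of $N$,
\begin{equation}\label{eq:track}
 d_{-\tau_j}(y,z_j)\le D_0\sqrt{\tau_j}\qquad\text{for }0\le j\le J .
\end{equation}
This is trivial for $j=J$. Suppose it holds for some $j\ge1$, and assume $N\ge\max\{D_0^2,9\}$. By Claim~\ref{cl:smallric}, $\int_{-\tau_{j-1}}^{-\tau_j}|R|(y,t)\,dt\le1$. So \eqref{eq:worldline} and \eqref{eq:centers} give
\[
 d_{-\tau_{j-1}}(y,z_{j-1})\le C\sqrt{\tau_{j-1}}+D_0\sqrt{\tau_j}\le(C+1)\sqrt{\tau_{j-1}} .
\]
Thus \eqref{eq:track} holds with $D_0=C+1$.

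Now let $r=\min\{\rho(y,-\tau_{j-1}),\sqrt{\tau_{j-1}}\}$. By \eqref{eq:elem} and \eqref{eq:track}, the ball $B_{-\tau_{j-1}}(y,r)$ lies in $B_{-\tau_j}(z_j,N\sqrt{\tau_j})$. By Claim~\ref{cl:smallric}, the metrics $g_i(t)$ with $t\in[-\tau_{j-1},-\tau_j]$ are $e^{2\eta}$-equivalent on it.

The curvature bound and thickness provide almost Euclidean normal coordinates on $B_{-\tau_{j-1}}(y,cr)$. For small $\eta$, all these metrics are therefore $(1+\delta_m)$-equivalent to the Euclidean metric in this chart. Also $R\ge-m/T\ge-r^{-2}$, since $\tau_0$ is small. Apply (F7), starting a small fixed multiple of $r^2$ before the time $-\tau_j$. We get $\rho(y,-\tau_j)\ge c_1r$ with $c_1=c_1(m,\kappa)$. In other words,
\[
 \frac{\rho(y,-\tau_j)}{\sqrt{\tau_j}}\ge c_1\sqrt N\,\min\Big\{\frac{\rho(y,-\tau_{j-1})}{\sqrt{\tau_{j-1}}},\,1\Big\}.
\]
Choose $N$ with $c_1\sqrt N\ge\Lambda\ge2$. Since $Q_i(-\tau_0)$ is bounded for large $i$, $\rho(y,-\tau_0)$ is bounded below independently of $i$ and $J$. Hence we can fix $J$, independently of $i$, so that
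\[
 \rho(y,-\tau_J)\ge\Lambda\sqrt{\tau_J}.
\]

Rescale so that $\tau_J=1$. By (F5), if $\Lambda$ is large, then $|Rm|\le(c\Lambda)^{-2}\le1$ on $B\times[-1,0]$, where $B=B_{-1}(y,c\Lambda)$. By (F5) and Shi's estimates, there is a time-independent function $0\le\xi\le1$ that vanishes on $B_{-1}(y,c\Lambda/2)$, equals $1$ outside $B$, and satisfies $|\Delta_{g_i(t)}\xi|\le C\Lambda^{-2}$ for $t\in[-1,0]$. Since $y$ is a center of $(x_i,0)$,
\[
 \xi(x_i)=\int\xi\,d\nu_{x_i,0;-1}-\int_{-1}^0\int\Delta\xi\,d\nu_{x_i,0;t}\,dt\le C\Lambda^{-2}.
\]
Fix $\Lambda$ so that the right side is less than $1$. Then $x_i\in B$. In the original scale this gives $|Rm|(x_i,0)\le\tau_J^{-1}$ for all large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Suppose that flows $g_i$ satisfy the hypotheses and that $\sup Q_i\to\infty$. For integers $j\ge2$, let $T_i(j)$ be the first time at which $Q_i=j$. Along a diagonal subsequence, $T_i(j)\to T(j)$ for each $j$. The numbers $T(j)$ increase to some $T_*$, which is positive by the doubling time estimate.

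Choose $j_i\to\infty$ so slowly that $t_i=T_i(j_i)\to T_*$. Then $Q_i(t_i)\to\infty$, while $Q_i(t_i-\tau)$ stays bounded for each small $\tau>0$.

The functions $\tau\mapsto\int_{t_i-\tau}^{t_i}P_{-,i}\,dt$ are monotone and bounded by $\Lambda$. A subsequence converges pointwise to a monotone function, whose increment over $[\tau,2\tau]$ tends to zero with $\tau$. So the flows $g_i(t_i+t)$ contradict Proposition~\ref{prop:sequence}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Choose $t_i\to T$ with $Q(t_i)\to\infty$. For fixed $\tau>0$,
\[
 Q(t_i-\tau)\to Q(T-\tau),\qquad \int_{t_i-2\tau}^{t_i-\tau}P_-\,dt\to\int_{T-2\tau}^{T-\tau}P_-\,dt .
\]
If the first assertion failed, the flows $g(t_i+t)$ would contradict Proposition~\ref{prop:sequence}. The other two assertions follow, because $\int_{2t-T}^t(T-s)^{-1}ds=\log2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CY}]
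We may assume $\Lambda\ge0$. The function $e^{-m\Lambda t}\Vol_{g(t)}(X)$ is nonincreasing. So if the volume does not tend to zero, it is bounded below. The diameter is bounded above by \eqref{eq:elem}. By the Bishop--Gromov theorem, the flow is $(\kappa,1)$-thick for some $\kappa>0$.

Since $\int_0^TP_-\,dt\le\Lambda T$, Theorem~\ref{thm:gap} shows that $Q$ is bounded. The flow then extends by Hamilton's criterion.
\end{proof}

\begin{remark}
Theorem~\ref{thm:ricci} controls $Ric$ only strictly before the time at which $R$ is known to be small. For this reason our argument does not settle the conjecture of Deng, Wang and Zhang~\cite{DWZ}, which predicts that a noncollapsed ancient flow with $Ric\ge0$ is static if its tangent flows at infinity are Ricci-flat cones.
\end{remark}

\end{document}
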